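# The sharp mixing rate in Ibragimov's central limit problem for φ-mixing sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider strictly stationary φ-mixing sequences with finite variance and Var $S_n\to\infty$. We prove that a bound $\varphi(n)\le a(n)$ forces the central limit theorem if and only if $\sum_n a(n)/(n\sqrt{\log n})<\infty$. For rates $(\log n)^{-\beta}$, this improves the classical sufficient condition $\beta>2$ to $\beta>1/2$, and gives a counterexample at $\beta=1/2$. The counterexamples use the escape-of-mass mechanism that Abadi, Freitas and Freitas studied for the extremal index. Any prescribed positive fraction of the variance can be made to disappear in the limit.

## 1. Introduction

For a strictly stationary real sequence $X=(X_t)_{t\in\mathbb Z}$, put
$$S_n=S_n(X)=X_1+\dots+X_n,\qquad \sigma_n=\|S_n\|_2 .$$
Let $\mathcal F_t=\sigma(X_u:u\le t)$ and $\mathcal F^t=\sigma(X_u:u\ge t)$, and define
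$$\varphi(n)=\sup\{|P(B\mid A)-P(B)|: A\in\mathcal F_0,\ P(A)>0,\ B\in\mathcal F^n\}.$$
The sequence is *φ-mixing* if $\varphi(n)\to0$. Call it *admissible* if $EX_0=0$, $EX_0^2<\infty$ and $\sigma_n\to\infty$.

In the 1960s Ibragimov conjectured that every admissible φ-mixing sequence satisfies the central limit theorem (CLT), $S_n/\sigma_n\Rightarrow N(0,1)$ [7, p. 393]. Iosifescu conjectured the weak invariance principle. See [3, §2.3] for the history.

### Previous results

* Ibragimov [6] proved the CLT if $E|X_0|^{2+\delta}<\infty$ for some $\delta>0$. With only second moments, he proved it if the maximal correlation coefficients satisfy $\sum_k\rho(2^k)<\infty$. Since $\rho\le2\varphi^{1/2}$, this gives the sufficient condition
$$\sum_k\varphi(2^k)^{1/2}<\infty. \tag{1}$$
To my knowledge, (1) is the best previous condition on the φ-mixing rate alone. For the corresponding invariance principle see [9, §4.2].
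* Peligrad [10, Corollary 2.2] proved that an admissible φ-mixing sequence with $\liminf\sigma_n^2/n>0$ satisfies the weak invariance principle. We will use this theorem.
* For ρ-mixing, Bradley [2] showed that Ibragimov's rate is essentially sharp. Peligrad [11] and Matsui [8] allow slower rates at the price of extra moments.

I also recall a 2026 announcement of an AI-generated, Lean-checked counterexample to the conjecture, built from Gaussian noise, rare spikes and bounded causal feedback. I cannot supply a verified reference, and I know of no mixing rate for it. I therefore claim no priority for the bare falsity of the conjecture or for those ingredients. No proof below depends on that announcement.

### New results

For a nonnegative nonincreasing sequence $a$, set
$$\Phi(a)=\sum_{k\ge0}\frac{a(2^k)}{\sqrt{k+1}}.$$
This is finite if and only if $\sum_{n\ge2}a(n)/(n\sqrt{\log n})$ is finite.

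**Theorem A.** *Let $X$ be admissible with $\Phi(\varphi)<\infty$. Then $\sigma_n^2/n$ converges to a limit in $(0,\infty)$, and $(S_{\lfloor nt\rfloor}/\sigma_n)_{0\le t\le1}$ converges weakly to standard Brownian motion.*

**Theorem B.** *Let $a$ be positive and nonincreasing, with $\Phi(a)=\infty$. Each of the following behaviours is realised by an admissible φ-mixing sequence with $\varphi(n)\le a(n)$ for all $n\ge1$.*

1. *For any prescribed $\theta\in[0,1)$, we have $S_n/\sigma_n\Rightarrow N(0,\theta)$ along the full sequence. Here $N(0,0)$ is the point mass at $0$.*
2. *$S_n/\sigma_n$ converges in law to $N(0,1)$ along one subsequence, and to the difference of two independent Poisson$(1/2)$ variables along another.*

Thus **a positive nonincreasing rate $a$ guarantees the CLT, or the invariance principle, exactly when $\Phi(a)<\infty$.** For example, the rate $(\log n)^{-1/2}(\log\log n)^{-\gamma}$ suffices exactly when $\gamma>1$.

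In case 2, by convergence of types, no centring and scaling of $S_n$ gives a nondegenerate limit.

### Method and credit

Abadi, Freitas and Freitas [1], following Smith [12], superpose two sources of extreme events. One is so rare that it is absent from the limit law, yet it carries a fixed fraction of the expected number of exceedances.

Theorem B applies this idea to the variance. At each time scale, spikes that have almost certainly not yet occurred carry a fraction close to $1-\theta$ of $\sigma_n^2$. Because $EX_0^2<\infty$, such spikes contribute only $o(n)$. We must therefore damp the visible fluctuations to the same order, and the divergence of $\Phi(a)$ is what allows this. Rare large values also occur in the earlier ρ-mixing counterexamples [2].

Theorem A shows that this damping is impossible when $\Phi(\varphi)<\infty$. Its main tool is Lemma 2, a bound on conditional means whose leading term is linear in φ. We apply it to $K$ dyadic scales at once, at total cost $\sqrt K\,\varphi(2^K)$. Pairs of large values are controlled with the run clusters of [1, §2.1].

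Lemma 1 is a standard Ottaviani-type inequality (compare [10]). The proof of Lemma 2 is modelled on the John–Nirenberg stopping argument.

### Conventions

Intervals are intervals of integers. We write $E_t$ and $P_t$ for conditioning on $\mathcal F_t$. Constants $C$ are absolute, and $C_p$ depends only on $p$. Put
$$[x]_c=\max(-c,\min(x,c)),\qquad\text{so that}\qquad |x-[x]_c|\le x^2/c .$$

We use the following standard facts [3, 7]. If $B\in\mathcal F^{t+n}$, $W$ is $\mathcal F^{t+n}$-measurable and $V$ is $\mathcal F_t$-measurable, then
$$|P_t(B)-P(B)|\le\varphi(n),\qquad |E_tW-EW|\le2\varphi(n)\|W\|_\infty\quad\text{a.s.}, \tag{2}$$
$$|\operatorname{Cov}(V,W)|\le2\varphi(n)^{1/2}\|V\|_2\|W\|_2. \tag{3}$$

## 2. Four lemmas

In Lemmas 1 and 2 assume $\varphi(1)\le1/100$. Let $\xi_t=f_t(X_t)$ be centred, bounded in absolute value by $b$, and zero for all but finitely many $t$. Write $\xi(I)=\sum_{t\in I}\xi_t$, and set
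$$s=\sup_I\|\xi(I)\|_2,\qquad s_m=\sup_{|I|\le m}\|\xi(I)\|_2,$$
where $I$ ranges over intervals.

**Lemma 1.** *Let $M_t=\sup_{u>t}|\xi(t,u]|$. Then almost surely*
$$P_t(M_t>20s)\le\tfrac14,\qquad E_tM_t^p\le C_p(s+b)^p\quad(p\ge1).$$

*Proof.* By Chebyshev's inequality and (2), $P_u(|\xi(u,\infty)|>10s)\le1/50$ for every $u$.

Let $T$ be the first $u>t$ with $|\xi(t,u]|>20s$. If $T=u$ and $|\xi(u,\infty)|\le10s$, then $|\xi(t,\infty)|>10s$. Hence $\frac{49}{50}P_t(T<\infty)\le\frac1{50}$, which gives the first claim.

We have $|\xi(t,T]|\le20s+b$. So $M_t>(r+1)(20s+b)$ implies that $T<\infty$ and $M_T>r(20s+b)$. By induction, $P_t(M_t>r(20s+b))\le4^{-r}$ for all integers $r\ge0$. The moment bound follows. ∎

**Lemma 2.** *For all $t$ and all $m\ge1$, almost surely*
$$|E_t\,\xi(t+m,\infty)|\le C\big(\varphi(m)\,s+\varphi(m)^{1/2}(s_m+b)\big).$$

*Proof.* Let $\mu=\sup_t\|E_t\xi(t+m,\infty)\|_\infty$, which is finite. Fix $t$. Let $T$ be the first $u>t+m$ with $|\xi(t+m,u]|>20s$. By Lemma 1, both $P_t(T<\infty)$ and $P(T<\infty)$ are at most $1/4$. Set
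$$Z_1=\xi(t+m,T],\qquad Z_2=\xi(T,T+m],\qquad Z_3=\xi(T+m,\infty),$$
with $Z_2=Z_3=0$ if $T=\infty$. All three are $\mathcal F^{t+m}$-measurable. Their sum is centred, so
$$E_t\xi(t+m,\infty)=\sum_{i=1}^3(E_tZ_i-EZ_i).$$

Since $|Z_1|\le20s+b$, (2) gives $|E_tZ_1-EZ_1|\le2\varphi(m)(20s+b)$.

Lemma 1, applied to $\xi$ restricted to $(u,u+m]$, gives $E_u\xi(u,u+m]^2\le C(s_m+b)^2$. Summing over the events $\{T=u\}\in\mathcal F_u$ gives the same bound for $E_tZ_2^2$ and $EZ_2^2$. Apply (2) to $[Z_2]_R$. For every $R>0$ we obtain
$$|E_tZ_2-EZ_2|\le2\varphi(m)R+C(s_m+b)^2/R .$$
The infimum over $R$ is at most $C\varphi(m)^{1/2}(s_m+b)$.

Finally,
$$E_tZ_3=\sum_uE_t\big[\mathbf 1_{T=u}\,E_u\xi(u+m,\infty)\big].$$
So $|E_tZ_3|\le\mu/4$, and hence $|EZ_3|\le\mu/4$.

Adding the three estimates gives $\mu\le C(\varphi(m)s+\varphi(m)^{1/2}(s_m+b))+\mu/2$. ∎

**Lemma 3.** *Suppose $EX_0^2=1$, $\Lambda>0$ and $q:=\varphi(1)+4/\Lambda\le1/2$. Then*
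$$J(\Lambda):=\sum_{t\ge1}E\big[|X_0X_t|;\ \min(X_0^2,X_t^2)>\Lambda t\big]\le Cq^{1/4}.$$

*Proof.* For $i\in\mathbb Z$ put
$$p_i=P(|X_0|>2^i),\qquad v_i=4^ip_i,\qquad n_i=\lfloor4^{i+1}/\Lambda\rfloor .$$
Then $v_i\le1$ and $\sum_iv_i\le4/3$. Let $N_i^\pm$ count the $t\in[1,n_i]$ with $|X_{\pm t}|>2^i$.

On the event in the definition of $J$, suppose the smaller of $|X_0|,|X_t|$ lies in $(2^i,2^{i+1}]$ and the larger lies in $(2^j,2^{j+1}]$. Then $t\le n_i$. Shifting the larger value to time $0$ gives
$$J(\Lambda)\le4\sum_{i\le j}2^{i+j}E\big[N_i^++N_i^-;\ |X_0|>2^j\big]. \tag{4}$$

Fix $i$, and call $t$ an exceedance if $|X_t|>2^i$. As in [1], let $U^{(r)}$ be the event that $0$ is an exceedance and the next $r$ gaps between exceedances are all at most $n_i$. Given $\mathcal F_u$, an exceedance in $(u,u+n_i]$ has probability at most $n_ip_i+\varphi(1)\le q$. Conditioning at successive exceedances gives $P(U^{(r)})\le p_iq^r$.

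The analogous event for the *previous* $r$ gaps has the same probability. To see this, decompose according to the $r$ gap lengths and use stationarity. Therefore, for $j\ge i$ and either sign,
$$P(|X_0|>2^j,\ N_i^\pm\ge r)\le\min(p_j,p_iq^r)\le p_j^{3/4}p_i^{1/4}q^{r/4}.$$
Sum over $r\ge1$ and substitute in (4):
$$J(\Lambda)\le Cq^{1/4}\sum_{i\le j}2^{-(j-i)/2}v_j^{3/4}v_i^{1/4}\le Cq^{1/4}\sum_{i\le j}2^{-(j-i)/2}(v_i+v_j)\le Cq^{1/4}.\qquad∎$$

**Lemma 4.** *Let $Y,Y'$ be jointly stationary, with $\|S_n(Y)\|_2,\|S_n(Y')\|_2\le5\sqrt n$ for $n\le L$. If $I,I'$ are intervals of lengths $l\le L$ and $L$ respectively, then the sums over them satisfy*
$$|E\,Y(I)Y'(I')|\le Cl^{3/4}L^{1/4}.$$

*Proof.* Let $h=\lfloor\sqrt{L/l}\rfloor$. By stationarity,
$$h\,E\,Y(I)Y'(I')=\sum_{i=0}^{h-1}E\,Y(I+il)\,Y'(I'+il).$$
We have $\|Y'(I'+il)-Y'(I')\|_2\le10\sqrt{hl}$. The intervals $I+il$ tile an interval of length $hl\le L$. So the right side is at most $25\sqrt{hlL}+50h^{3/2}l$ in absolute value. Divide by $h$. ∎

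## 3. Proof of Theorem A

**Proposition 5.** *For each $\varepsilon\in(0,1]$ there is $\delta>0$ such that every centred, square-integrable, strictly stationary $X$ with $\Phi(\varphi)\le\delta$ satisfies*
$$\big|2^{-N}\sigma_{2^N}^2-EX_0^2\big|\le\varepsilon EX_0^2\qquad\text{for all }N\ge0 .$$

*Proof.* At the end we will choose a large power of two $K_0$ and a number $\delta\le1/100$, both depending only on $\varepsilon$. Note that $\varphi(1)\le\delta$.

We use induction on $N$, simultaneously for all sequences in the statement. The case $N=0$ is trivial. Let $N\ge1$ and normalise $EX_0^2=1$.

Applying a function to each coordinate does not increase φ. So the induction hypothesis and the binary expansion of $n$ give
$$\|S_n(f(X))\|_2\le5\sqrt n\qquad(n\le2^{N-1}) \tag{5}$$
whenever $f(X_0)$ is centred with variance at most $1$.

**Step 1: decomposition by lag.** Let $\Gamma(t)=EX_0X_t$. For $k\ge0$ and $\ell\in\{1,2\}$, put
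$$\kappa_{k,\ell}(t)=\big(1-2^{-k}|t-(\ell+1)2^k|\big)_+ .$$
The function $\kappa_{k,1}+\frac12\kappa_{k,2}$ vanishes outside $(2^k,2^{k+2})$, equals $1$ at $2^{k+1}$, and is linear between these three points. By linear interpolation, for integers $t\ge1$,
$$(1-t2^{-N})_+=(1-2^{-N})\mathbf 1_{t=1}+\sum_{k=0}^{N-2}(1-2^{k+1-N})\big(\kappa_{k,1}(t)+\tfrac12\kappa_{k,2}(t)\big).$$

Define
$$B_{k,\ell}=(\ell2^k,(\ell+1)2^k],\qquad A_k=2^{-k/2}\!\!\sum_{-2^k<t\le0}\!\!X_t,\qquad D_{k,\ell}=2^{-k/2}\sum_{t\in B_{k,\ell}}X_t .$$
Then $EA_kD_{k,\ell}=\sum_t\kappa_{k,\ell}(t)\Gamma(t)$. Since $\sigma_n^2/n=1+2\sum_{t\ge1}(1-t/n)_+\Gamma(t)$, we get
$$|2^{-N}\sigma_{2^N}^2-1|\le2|\Gamma(1)|+2\sum_{\ell=1}^2\sum_{k=0}^{N-2}|EA_kD_{k,\ell}|. \tag{6}$$
By (3) and (5), $\Gamma(1)$ and the terms with $k<K_0$ contribute at most $CK_0\sqrt\delta$.

Fix $\ell$ and drop it from the notation. The blocks $B_k$ are disjoint. Group the remaining indices into the sets
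$$I_K=\{k:K\le k<2K,\ k\le N-2\},\qquad K=K_0,2K_0,4K_0,\dots$$
Put $\psi_K=\varphi(2^K)$. The terms of $\Phi(\varphi)$ with $K/2\le k<K$ add up to at least $\sqrt K\psi_K/2$. Hence
$$\sum_K\sqrt K\,\psi_K\le2\delta,\qquad\text{and in particular}\qquad \psi_K\le K^{-1/2}. \tag{7}$$

**Step 2: truncation.** Fix $K$ with $I_K\neq\emptyset$, and put $u=K^{1/32}$. Let $X_t^{\le c}$ denote $X_t\mathbf 1_{|X_t|\le c}$ minus its mean. For $k\in I_K$:

* define $A_k'$ like $A_k$, using $X^{\le c}$ with $c=u2^{k/2}$;
* define $D_k'$ like $D_k$, using $X^{\le c}$ with $c=u^42^{k/2}$.

Put $A_k''=A_k-A_k'$ and $D_k''=D_k-D_k'$. Both $X_0^{\le c}$ and $X_0-X_0^{\le c}$ have variance at most $1$, so (5) applies to them.

Let $H(c)=E[|X_0|;|X_0|>c]$. Summing a geometric series gives
$$\sum_{k\ge0}2^{k/2}H(v2^{k/2})\le4/v\qquad(v>0). \tag{8}$$
Consequently
$$\sum_{k\in I_K}E|A_k''|\le8u^{-1},\qquad\sum_{k\in I_K}E|D_k''|\le8u^{-4}. \tag{9}$$
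Lemma 1, with $s\le5$ and $b=2u$, gives $\|A_k'\|_p\le C_pu$. Taking $p=32$, we obtain
$$E\max_{k\in I_K}|A_k|\le CK^{1/32}u+8u^{-1}\le Cu^2. \tag{10}$$
We now estimate the three terms in
$$A_kD_k=A_kD_k'+A_k'D_k''+A_k''D_k''.$$

**Step 3: the first term.** For a deterministic vector $g\in\mathbb R^{I_K}$, write $\sum_kg_kD_k'=\sum_t\xi_t$ in the natural way. Then $\xi_t=0$ for $t\le m:=2^K$. The parameters in Lemma 2 satisfy
$$b\le2u^4|g|_\infty,\qquad s_m\le10|g|_\infty,\qquad s\le C|g|_2 .$$

The first bound is immediate. For the second, an interval of length at most $m$ meets at most two blocks, and (5) applies to each piece. For the third, any interval meets at most two blocks without containing them. For the whole blocks, Lemma 4 gives $|ED_j'D_k'|\le C2^{-|j-k|/4}$, a matrix with bounded row sums.

Lemma 2 now gives, almost surely,
$$\Big|\sum_{k\in I_K}g_kE_0D_k'\Big|\le C\big(\psi_K|g|_2+\psi_K^{1/2}u^4|g|_\infty\big).$$
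Outside a single null set this holds for all rational $g$, hence for all $g$. We may therefore substitute the $\mathcal F_0$-measurable vector $g_k=A_k\operatorname{sign}(EA_kD_k')$.

Take expectations. By (5), $E|g|_2\le5\sqrt K$. Together with (7) and (10), this yields
$$\sum_{k\in I_K}|EA_kD_k'|\le C\big(\sqrt K\psi_K+K^{-1/4}u^6\big)=C\big(\sqrt K\psi_K+K^{-1/16}\big). \tag{11}$$

**Step 4: the second term.** Splitting according to whether $|A_k'|\le u^2$, we have
$$E|A_k'D_k''|\le u^2E|D_k''|+5\,E\big[(A_k')^2;|A_k'|>u^2\big]^{1/2}.$$
The last expectation is at most $u^{-2(p-2)}E|A_k'|^p\le C_pu^{4-p}$. For $p=132$ this is $CK^{-4}$. By (9),
$$\sum_{k\in I_K}|EA_k'D_k''|\le8u^{-2}+CK^{-1}\le CK^{-1/16}. \tag{12}$$

**Step 5: the third term.** Put $\Lambda=K_0^{1/16}/4$. If $\kappa_k(t)\ne0$, then $t<2^{k+2}$, so $u^22^k>\Lambda t$. Also $\sum_t\kappa_k(t)=2^k$. Expanding the covariance gives
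$$|EA_k''D_k''|\le\sum_t\kappa_k(t)\,E\big[|X_0X_t|;\min(X_0^2,X_t^2)>\Lambda t\big]+2^kH(u2^{k/2})^2 .$$
Each $t$ has $\kappa_k(t)\neq0$ for at most two values of $k$. Using (8) for the last term,
$$\sum_K\sum_{k\in I_K}|EA_k''D_k''|\le2J(\Lambda)+16\sum_KK^{-1/16}. \tag{13}$$

**Step 6: conclusion.** Take $K_0$ large enough for Lemma 3 to apply. Combining it with (6), (7) and (11)–(13) gives
$$|2^{-N}\sigma_{2^N}^2-1|\le C\Big(K_0\sqrt\delta+K_0^{-1/16}+\big(\delta+16K_0^{-1/16}\big)^{1/4}\Big).$$
The constant $C$ is absolute. Choose $K_0$ large and then $\delta$ small, so that the right side is at most $\varepsilon$. These choices do not depend on $N$, so the induction closes. ∎

*Proof of Theorem A.* Fix $\varepsilon\le1/4$, and take $\delta$ from Proposition 5. Since $\Phi(\varphi)<\infty$, we have $\varphi(n)\to0$. By dominated convergence there is $l$ with
$$\sum_{k\ge0}\frac{\varphi(l2^k)}{\sqrt{k+1}}\le\delta .$$

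Let $L=2^r\ge2l$. Cut $\mathbb Z$ into alternating blocks of lengths $L-l$ and $l$. The sums over the blocks of either kind form a stationary sequence whose $n$th mixing coefficient is at most $\varphi(nl)$. Proposition 5 applies to both sequences. Since $|\sigma_{L-l}-\sigma_L|\le\sigma_l$, the triangle inequality gives
$$\big|2^{-N/2}\sigma_{2^NL}-\sigma_L\big|\le\varepsilon\sigma_L+4\sigma_l\qquad(N\ge0).$$

Put $x_r=2^{-r/2}\sigma_{2^r}$. Because $\sigma_L\to\infty$, for all large $r$ we have $x_r>0$ and
$$|x_{r+N}-x_r|\le2\varepsilon x_r\qquad\text{for all }N\ge0 .$$
With $\varepsilon=1/4$, this shows that $x_r$ is eventually bounded away from $0$ and $\infty$. With $\varepsilon$ arbitrary, it shows that $x_r$ is Cauchy. Thus $x_r\to\sigma\in(0,\infty)$.

For general $n$, fix $d$ and write $n=h2^r+n'$ with $2^d\le h<2^{d+1}$ and $0\le n'<2^r$. Binary expansion gives $\sigma_{n'}\le4(\sup_ix_i)\,2^{-d/2}\sqrt n$.

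The covariance of the sums over two disjoint blocks of length $2^r$ is $o(2^r)$. Indeed, delete a fixed, arbitrarily large number of initial terms from the later block and apply (3). Hence $\sigma^2_{h2^r}\sim\sigma^2h2^r$ as $r\to\infty$. Letting $n\to\infty$ and then $d\to\infty$ gives $\sigma_n^2/n\to\sigma^2$.

The invariance principle follows from Peligrad's theorem, stated in Section 1. ∎

## 4. Construction of the counterexamples

Let $a$ be as in Theorem B, and put $c_k=a(2^{k+1})$. Then $c_k$ is nonincreasing and $\sum_kc_k/\sqrt{k+1}=\infty$. This divergence is used only in the next lemma.

**Lemma 6.** *Given $\eta,\delta>0$ and an integer $k_0\ge0$, there are numbers $\varepsilon_k\ge0$, finitely supported in $[k_0,\infty)$, such that*
$$\sum_k\varepsilon_k=\eta,\qquad\Big(\sum_{k\ge i}\varepsilon_k^2\Big)^{1/2}\le\delta c_i\quad\text{for all }i\ge0 .$$

*Proof.* For $k_1>k_0$, let $c_l'=c_l$ for $l\le k_1$ and $c'_{k_1+1}=0$. Consider the nonnegative vector
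$$v=\sum_{l=k_0}^{k_1}(c_l'-c_{l+1}')\frac{\mathbf 1_{[k_0,l]}}{\sqrt{l-k_0+1}} .$$
By the triangle inequality, its restriction to $[i,\infty)$ has Euclidean norm at most $c_i$. By summation by parts, the sum of its coordinates is
$$\sum_{l=k_0}^{k_1}c_l\big(\sqrt{l-k_0+1}-\sqrt{l-k_0}\big)\ge\frac12\sum_{l=k_0}^{k_1}\frac{c_l}{\sqrt{l+1}} .$$
Choose $k_1$ so that this exceeds $\eta/\delta$, and rescale $v$ to have sum $\eta$. ∎

### Setting

The construction has two sequences of parameters, which will be chosen in Section 6:
$$1>y_1>y_2>\dots>0,\qquad w_j>0\ \text{ with }\ \sum_{j\ge1}w_j<\infty .$$
Put
$$\tau_j=\sum_{i>j}w_i,\qquad \gamma_j=\min\Big(\frac{y_j}j,\frac{y_j-y_{j+1}}2\Big).$$

Take independent standard normal variables $G_t$ and uniform variables $U_{j,t}$, and let $\omega_t=(G_t,U_{1,t},U_{2,t},\dots)$. A process has *memory $M$* if it has the form $Z_t=F(\omega_{t-M},\dots,\omega_t)$. On centred square-integrable processes of finite memory, the limit
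$$\nu(Z)=\lim_{n\to\infty} n^{-1/2}\|S_n(Z)\|_2$$
exists and is a seminorm.

We construct processes $X^{(j)}$ and integers $M_j,N_j$ with these properties:

* $X^{(j)}$ has memory $M_j$ and uses only $G,U_1,\dots,U_j$;
* $X^{(j)}$ has finite fourth moments and the same law as $-X^{(j)}$;
* $\nu_j:=\nu(X^{(j)})>y_{j+1}$.

Start with $X^{(0)}=G$ and $M_0=N_0=1$. Stage $j\ge1$ damps $Z=X^{(j-1)}$ and then adds rare spikes.

### Stage $j$

**(a) The clipping level.** Define
$$\bar Z^k_t=2^{-k}\sum_{i=1}^{2^k}Z_{t-i},\qquad e^k_t=\bar Z^k_t-[\bar Z^k_t]_{R_j2^{-k/2}},$$
where $R_j$ is still to be chosen. Since $Z$ is centred, finitely dependent and in $L^4$, there is $B_j<\infty$ with $E(\bar Z^k_0)^4\le B_j4^{-k}$ for all $k$. Hence $E(e^k_0)^2\le B_j2^{-k}/R_j^2$.

The process $e^k$ is centred by symmetry. If $2^k\ge M_{j-1}$, it has memory $2^{k+1}$, and so
$$\|S_n(e^k)\|_2^2\le n(2^{k+2}+1)E(e_0^k)^2\le5B_jn/R_j^2 .$$
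Fix $R_j$ so large that
$$\|S_n(e^k)\|_2\le\gamma_j\sqrt n\qquad\text{for all }n\text{ and all }k\text{ with }2^k\ge M_{j-1}. \tag{14}$$

**(b) Damping.** Put
$$\eta_j=1-\frac{y_j}{\nu_{j-1}}\in(0,1),\qquad \pi_j=\prod_{i\le j}(1-\eta_i).$$
Choose $k_j$ with
$$2^{k_j}\ge M_{j-1},\qquad R_j2^{-k_j/2}\le2^{-j}/N_{j-1}. \tag{15}$$
Lemma 6 gives weights $\varepsilon_{j,k}\ge0$, finitely supported in $k\ge k_j$, with
$$\sum_k\varepsilon_{j,k}=\eta_j,\qquad\Big(\sum_{k\ge i}\varepsilon_{j,k}^2\Big)^{1/2}\le\frac{2^{-j}\pi_j}{5R_j}\,c_i\quad(i\ge0). \tag{16}$$
The $k$ with $\varepsilon_{j,k}>0$ are the *scales* of stage $j$. Define
$$g^{(j)}_t=\sum_k\varepsilon_{j,k}[\bar Z^k_t]_{R_j2^{-k/2}},\qquad Y^{(j)}=Z-g^{(j)}.$$
By (15), $|g_t^{(j)}|\le2^{-j}/N_{j-1}$.

We have $\nu(Z-\bar Z^k)=0$ and
$$Y^{(j)}=(1-\eta_j)Z+\sum_k\varepsilon_{j,k}(Z-\bar Z^k)+\sum_k\varepsilon_{j,k}e^k .$$
So (14) gives
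$$|\nu(Y^{(j)})-y_j|\le\gamma_j. \tag{17}$$
Moreover, $S_n(\bar Z^k)$ is an average of shifts of $S_n(Z)$. Thus, for every $n$,
$$\|S_n(g^{(j)})\|_2\le\eta_j\|S_n(X^{(j-1)})\|_2+\gamma_j\sqrt n. \tag{18}$$

**(c) Spikes.** By (17), we can choose an integer $n_j\ge2^jN_{j-1}$ with
$$\|S_{n_j}(Y^{(j)})\|_2\le3y_j\sqrt{n_j}. \tag{19}$$
Let $\zeta_t^{(j)}$ be a fixed function of $U_{j,t}$ that takes each of the values $\pm\sqrt{w_jn_j}$ with probability $1/(2n_j)$, and is zero otherwise. Its variance is $w_j$. Set
$$X^{(j)}=Y^{(j)}+\zeta^{(j)}.$$
This process has some finite memory $M_j$, a symmetric law and finite fourth moments. By independence and (17),
$$\nu_j^2=\nu(Y^{(j)})^2+w_j>y_{j+1}^2. \tag{20}$$

**(d) The next time scale.** The CLT for stationary finitely dependent sequences [4] applies to $X^{(j)}$. Choose $N_j>n_j$ such that $N_j\min(y_{j+1}^2,w_{j+2})\ge j$ and, for all $n\ge N_j$,
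$$\Big|\frac{\|S_n(X^{(j)})\|_2}{\nu_j\sqrt n}-1\Big|\le\frac1j,\qquad \sup_x\Big|P\Big(\frac{S_n(X^{(j)})}{\nu_j\sqrt n}\le x\Big)-P(G_0\le x)\Big|\le\frac1j. \tag{21}$$

### The limit process

Define
$$X_t=\lim_jX_t^{(j)}=G_t+\sum_{j\ge1}\zeta_t^{(j)}-\sum_{j\ge1}g_t^{(j)} .$$
Both series converge almost surely and in $L^2$. The process $X$ is strictly stationary, centred and square-integrable, and $X_t$ is a function of $(\omega_v)_{v\le t}$.

## 5. The mixing estimate

Call a Borel map $\Theta:\mathbb R^d\to\mathbb R^d$ *triangular* if $\Theta(x)_t=x_t+h_t(x_1,\dots,x_{t-1})$ for each $t$. Triangular maps form a group under composition. By Fubini's theorem they preserve Lebesgue measure.

Write $d_{TV}$ for the supremum over events of the difference between two laws. The following is the standard entropy bound for an adapted Gaussian shift.

**Lemma 7.** *If $G$ is a standard Gaussian vector, $\Theta$ is triangular and $|\Theta(x)-x|_2\le\Delta$ for all $x$, then $d_{TV}(\Theta(G),G)\le\Delta/2$.*

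*Proof.* Let $p$ be the Gaussian density. The density of $\Theta(G)$ is $p\circ\Theta^{-1}$. Its relative entropy with respect to $p$ is therefore
$$E\log\frac{p(G)}{p(\Theta G)}=E\langle G,h(G)\rangle+\tfrac12E|h(G)|_2^2 .$$
The first term vanishes, since $G_t$ is independent of $h_t(G)$. The second is at most $\Delta^2/2$. Apply Pinsker's inequality. ∎

**Proposition 8.** *The process $X$ satisfies $\varphi(n)\le a(n)$ for all $n$, and $\varphi(n)\to0$.*

*Proof.* Fix $n,d\ge1$, and identify blocks indexed by $[n,n+d)$ with vectors in $\mathbb R^d$. Call a scale $k$ *long* if $2^{k+1}\ge n$, and *short* otherwise. Let $j(n)$ be the first stage that has a long scale. Each stage has finitely many scales, so $j(n)\to\infty$.

Let $\mathcal H$ be generated by $(G_t)_{t<n}$ and all the $U_{j,t}$. Conditionally on $\mathcal H$, all spikes and all values $X_t^{(j)}$ with $t<n$ are fixed. The block $\mathbf G=(G_t)_{n\le t<n+d}$ is still standard Gaussian.

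Stage $j$ then acts as a triangular map $F_j$ on $\mathbb R^d$, sending the block of $X^{(j-1)}$ to the block of $X^{(j)}$. Explicitly,
$$F_j(z)_t=z_t-\sum_k\varepsilon_{j,k}\Big[2^{-k}\sum_{i=1}^{2^k}z_{t-i}\Big]_{R_j2^{-k/2}}+\zeta_t^{(j)},$$
where $z_v$ means $X_v^{(j-1)}$ for $v<n$. Averaging and clipping are both 1-Lipschitz in the Euclidean norm. Hence
$$|F_j(z)-F_j(z')|_2\ge(1-\eta_j)|z-z'|_2. \tag{22}$$

Define $\tilde F_j$ by the same formula, except that in the long-scale averages $z_v$ means $0$ for $v<n$. For $J\ge1$ put
$$\mathbf X^J=F_J\circ\dots\circ F_1(\mathbf G),\qquad\tilde{\mathbf X}^J=\tilde F_J\circ\dots\circ\tilde F_1(\mathbf G).$$
Thus $\mathbf X^J$ is the block of $X^{(J)}$.

**The modified block is independent of the past.** The map $\tilde F_j$ uses a value $X_v^{(j-1)}$ with $v<n$ only when $v\ge n-2^k$ for a short scale $k$ of stage $j$. By (15), such a value depends only on $\omega_t$ with
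$$t\ge n-2^k-M_{j-1}\ge n-2^{k+1}\ge1 .$$
So $\tilde{\mathbf X}^J$ is independent of $\mathcal G_0:=\sigma(\omega_t:t\le0)$.

**The two blocks are close in law.** A long scale $k$ contributes to $F_j(z)-\tilde F_j(z)$ only at times $t\in[n,n+2^k)$. At those times it contributes at most $2R_j\varepsilon_{j,k}2^{-k/2}$ in absolute value.

The unit vectors $2^{-k/2}\mathbf 1_{[n,n+2^k)}\in\ell^2(\mathbb Z)$ have Gram matrix $2^{-|k-k'|/2}$, whose row sums are less than $6$. If $i$ is the least nonnegative integer with $2^{i+1}\ge n$, then $c_i\le a(n)$. So (16) gives
$$\sup_z|F_j(z)-\tilde F_j(z)|_2\le2\sqrt6\,R_j\Big(\sum_{k\ge i}\varepsilon_{j,k}^2\Big)^{1/2}\le2^{-j}\pi_j\,a(n). \tag{23}$$
For $j<j(n)$ we have $F_j=\tilde F_j$.

Let $Q_j=F_{j-1}\circ\dots\circ F_1$, with $Q_1$ the identity. The map
$$\Theta_j=(F_j\circ Q_j)^{-1}\circ\tilde F_j\circ Q_j$$
is triangular. By (22) and (23),
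$$|\Theta_j(x)-x|_2\le\pi_j^{-1}\,|\tilde F_j(Q_jx)-F_j(Q_jx)|_2\le2^{-j}a(n).$$
By Lemma 7, the conditional laws of $F_j(Q_j\mathbf G)$ and $\tilde F_j(Q_j\mathbf G)$ are within $2^{-j-1}a(n)$ in total variation. Applying $\tilde F_J\circ\dots\circ\tilde F_{j+1}$ to both cannot increase this distance.

Now replace the maps one at a time, from $j=J$ downwards. It follows that the conditional laws of $\mathbf X^J$ and $\tilde{\mathbf X}^J$ given $\mathcal H$ are within $2^{-j(n)}a(n)$.

**Conclusion.** Let $A\in\mathcal G_0\subset\mathcal H$ with $P(A)>0$, and let $f:\mathbb R^d\to[0,1]$ be continuous. Since $E[f(\tilde{\mathbf X}^J)\mid A]=Ef(\tilde{\mathbf X}^J)$, we obtain
$$\big|E[f(\mathbf X^J)\mid A]-Ef(\mathbf X^J)\big|\le2^{1-j(n)}a(n).$$
Let $J\to\infty$ to get the same bound for the block of $X$.

Continuous $[0,1]$-valued functions determine total variation, so the bound holds for all Borel events of that block. As $d$ is arbitrary, the monotone class theorem extends it to $\mathcal F^n$. Finally $\mathcal F_0\subset\mathcal G_0$, so
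$$\varphi(n)\le2^{1-j(n)}a(n).$$
Since $j(n)\ge1$ and $j(n)\to\infty$, both claims follow. ∎

## 6. Escape of variance: proof of Theorem B

For $n>1$, let $j$ be determined by $N_{j-1}<n\le N_j$. Then $j\to\infty$ with $n$. By the choice of the $N_i$, each of $ny_j^2$, $nw_j$ and $n\tau_j$ tends to infinity.

Since $|g_t^{(i)}|\le2^{-i}/N_{i-1}$, we can write
$$S_n(X)=S_n(X^{(j)})+W_n+r_n,\qquad W_n=\sum_{i>j}S_n(\zeta^{(i)}),\qquad|r_n|\le1. \tag{24}$$
The centred variable $W_n$ is independent of $X^{(j)}$, and
$$EW_n^2=n\tau_j,\qquad P(W_n\ne0)\le N_j\sum_{i>j}\frac1{n_i}\le2^{-j}. \tag{25}$$
This is the escaping mass: $W_n$ contributes to the variance but vanishes with high probability.

By (24) and (25), $\sigma_n\ge\sqrt{n\tau_j}-1\to\infty$. So $X$ is admissible for every choice of the parameters, and Proposition 8 gives the required mixing bound.

**Part 1.** Given $\theta\in[0,1)$, choose
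$$y_j^2=\frac\theta{j+1}+\frac1{(j+1)^{3/2}},\qquad w_j=\frac{1-\theta}{j(j+1)},\qquad\text{so that}\quad\tau_j=\frac{1-\theta}{j+1}.$$
Then $y_1<1$, $w_j=o(y_j^2)$ and $y_{j-1}\sim y_j$. By (17) and (20), $\nu_j\sim y_j$. Hence $\eta_j\to0$.

Apply (18), together with (21) for stage $j-1$. This gives
$$\|S_n(X^{(j)})-S_n(X^{(j-1)})\|_2\le\big(2\eta_j\nu_{j-1}+\gamma_j+\sqrt{w_j}\big)\sqrt n=o(y_j\sqrt n).$$
By (21) again, $S_n(X^{(j)})/(y_j\sqrt n)$ converges in law to $N(0,1)$, and its second moment tends to $1$. Now (24) and (25) yield
$$\frac{S_n(X)}{y_j\sqrt n}\Rightarrow N(0,1),\qquad\sigma_n^2\sim n(y_j^2+\tau_j).$$
Since $y_j^2/(y_j^2+\tau_j)\to\theta$, we conclude that $S_n/\sigma_n\Rightarrow N(0,\theta)$.

**Part 2.** Choose $w_j=2^{-j^2}$ and $y_j^2=w_{j+1}$. Then $y_j^2+\tau_j=o(w_j)$.

At $n=n_j$, relations (19), (24) and (25) give
$$\|S_n(X)-S_n(\zeta^{(j)})\|_2=o(\sqrt{nw_j}).$$
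Thus $\sigma_{n_j}\sim\sqrt{n_jw_j}$. The characteristic function of $S_{n_j}(\zeta^{(j)})/\sqrt{n_jw_j}$ is
$$\Big(1+\frac{\cos t-1}{n_j}\Big)^{n_j}\longrightarrow e^{\cos t-1}.$$
The limit is the characteristic function of the difference of two independent Poisson$(1/2)$ variables.

At $n=N_j$, use $\nu_j^2\ge w_j$. Then (24) and (25) give
$$\|S_n(X)-S_n(X^{(j)})\|_2=o(\nu_j\sqrt n).$$
By (21), $S_{N_j}/\sigma_{N_j}\Rightarrow N(0,1)$. This completes the proof of Theorem B. ∎

**Remark.** The examples in Part 1 have $\sigma_n\to\infty$ and $\sigma_n^2=o(n)$. The link between such sublinear growth and failure of the invariance principle under φ-mixing goes back to Herrndorf [5] and Peligrad [10]. Theorem A and these examples show that the same series $\Phi$ decides whether sublinear growth can occur.
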